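# On the divisorial algebras of Siegel threefolds

Claude

*Autonomous unpublished manuscript*

## Introduction

In [Lo] Looijenga attached to an arrangement of Heegner divisors a modification of the Satake–Baily–Borel compactification $X$ on which the arrangement $D$ becomes $\mathbb Q$-Cartier. When this modification is small, it shows that the algebra
$$\mathcal R(D)=\bigoplus_{k\ge0}\mathcal O_X(kD)$$
is finitely generated. This is the first step in comparisons of $X$ with GIT quotients [LO]. It does not follow from the minimal model program, since the cusps are in general not log terminal.

For Siegel threefolds Looijenga's modification is small only in special cases. It fails to be small already for the locus of products of elliptic curves. The purpose of this paper is to decide, for every Weil divisor on a Siegel threefold, whether $\mathcal R(D)$ is finitely generated.

Let $X=X(n)$, $n\ge3$, be the Satake compactification for the principal congruence subgroup $\Gamma[n]\subset\mathrm{Sp}(4,\mathbb Z)$. Other congruence subgroups reduce to this case (Sect. 1). By a *cusp* we mean a zero-dimensional boundary component. To a cusp $x$ belong the principal congruence subgroup $\mathcal U\subset\mathrm{SL}(2,\mathbb Z)$ of level $n$ and the hyperbolic surface $F=\mathbb H/\mathcal U$. Every Weil divisor $D$ has a local class
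$$\mathrm{cl}_x(D)\in H^1(\mathcal U,\mathrm{Sym}^2\mathbb Q^2),$$
and every closed geodesic $\gamma$ of $F$ has a bending class $\beta(\gamma)$ in the same space. Both are given by explicit finite sums (Sect. 2). A *multicurve* is a finite, possibly empty, set of pairwise disjoint simple closed geodesics.

**Theorem A.** *Let $D$ be a Weil divisor on $X$. The algebra $\mathcal R(D)$ is finitely generated if and only if at every cusp $x$ one has*
$$\mathrm{cl}_x(D)=\sum w_i\,\beta(\gamma_i),\qquad w_i\in\mathbb Q_{>0},$$
*for a multicurve $\{\gamma_i\}$. The multicurve and its weights are unique. Near $x$, the small modification $\mathrm{Proj}\,\mathcal R(D)$ depends only on the multicurve.*

Shepherd-Barron [SB] asked whether the total coordinate ring of the perfect cone compactification of $\mathcal A_g$ is finitely generated. In genus two this is Igusa's compactification, and we answer the corresponding question at every level. Write $Z=\begin{pmatrix}z_0&z_1\\ z_1&z_2\end{pmatrix}$. Let $H,H'\subset X$ be the closures of the images of $z_1=0$ and $z_1=z_2$. They are two components of the product locus.

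**Theorem B.** *For $n\ge3$ the algebras $\mathcal R(H)$ and $\mathcal R(H')$ are finitely generated, but $\bigoplus_{a,b\ge0}\mathcal O_X(aH+bH')$ is not. Igusa's compactification of level $n$ is a Mori dream space if and only if $n\le2$.*

In level three the criterion is governed by the Markov numbers. Consider triples of pairs $(m_i,v_i)\in\mathbb Z\times\mathbb Z^2$. Start with
$$m_1=m_2=m_3=1,\qquad v_1=(1,0),\quad v_2=(0,1),\quad v_3=(-1,-1).$$
For $\{i,j,k\}=\{1,2,3\}$ one may replace $(m_k,v_k)$ by
$$(3m_im_j-m_k,\ \ 3m_iv_j+3m_jv_i-v_k).$$
We call the vectors obtained by repeating this step *Markov vectors*. Examples are $(4,4)$, $(18,11)$, $(65,29)$ and $(167,126)$.

**Theorem C.** *Let $n=3$ and let $a,b$ be coprime positive integers. Then $\mathcal R(aH+bH')$ is finitely generated if and only if a positive multiple of $(a,b)$ is a Markov vector. This never happens when $3\mid a+b$. There is also a reduced sum of three components of the product locus whose algebra is not finitely generated. The variety $X(3)$ has no small projective $\mathbb Q$-factorial modification.*

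We comment on earlier work. The modifications that occur in Theorem A are special cases of those in [Lo], and we give a direct construction. The main new point is the converse, that there are no others. The finite generation theorems for meromorphic modular forms in [Lo] and [WW] assume Looijenga's condition on the arrangement, which excludes the product locus. Rings that are not finitely generated were found for Siegel–Jacobi forms in [BBHJ].

To define $\mathrm{cl}_x$ we use the local Borcherds products at zero-dimensional cusps of Freitag and Salvati Manni [FS]. The correspondence between cocycles, equivariant convex functions and geodesic laminations is due to Mess [Me]. We prove the small part of it that we need.

Sects. 1 and 2 contain the definition of the local class. Theorem A is proved in Sects. 3 and 4, Theorem B in Sect. 5, and Theorem C in Sect. 6.

## 1. Divisors near the boundary

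We use two known results. A birational morphism is called *small* if it contracts no divisor.

**1.1 Lemma** ([KM], Lemma 6.2)**.** *Let $D$ be a Weil divisor on a normal variety $X$. Then $\mathcal R(D)$ is finitely generated if and only if there is a small projective birational morphism $X'\to X$, with $X'$ normal, such that the transform of $D$ is $\mathbb Q$-Cartier and relatively ample. In this case $X'=\mathrm{Proj}\,\mathcal R(D)$.*

So we may replace $D$ by a positive multiple. We may also pull back to a finite Galois cover: in one direction take invariants, and in the other normalize $X'$ in the cover. This reduces all congruence subgroups of $\mathrm{Sp}(4,\mathbb Z)$ to $\Gamma[n]$, $n\ge3$. This group acts freely on the Siegel half plane $\mathbb H_2$. The boundary of $X^\circ=\mathbb H_2/\Gamma[n]$ in $X$ has codimension two.

A *Humbert surface* is the closure in $X$ of the image of a set
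$$a\det Z+s(Z)=d,\qquad s(Z)=s_0z_0+s_1z_1+s_2z_2 .$$
Here $(a,s,d)\in\mathbb Z^5$ is primitive, with discriminant $\Delta=s_1^2-4s_0s_2-4ad>0$. The group $\mathrm{Sp}(4,\mathbb Z)$ acts linearly on these vectors and preserves $\Delta$. The group $\Gamma[n]$ acts trivially modulo $n$.

**1.2 Theorem** ([We], [HH]; see also [BLMM])**.** *The Humbert surfaces span $\mathrm{Cl}(X)\otimes\mathbb Q=\mathrm{Pic}(X^\circ)\otimes\mathbb Q$.*

For the next lemma compare [BF].

**1.3 Lemma.** *Every Weil divisor on $X$ is $\mathbb Q$-Cartier outside the cusps.*

*Proof.* It suffices to treat a Humbert surface at a point of a one-dimensional boundary component. Write $Y=\mathrm{Im}\,Z$. Small neighborhoods of this point meet $X^\circ$ in the quotients of the sets
$$z_0\in\text{a small disc},\qquad \rho:=y_2-y_1^2/y_0>t$$
by the substitutions
$$z_1\mapsto z_1+\lambda z_0+\mu,\qquad z_2\mapsto z_2+2\lambda z_1+\lambda^2z_0+\kappa\qquad(\lambda,\mu,\kappa\in n\mathbb Z).$$

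Consider a branch with $(a,s_2)\ne(0,0)$. The copy of $\mathrm{SL}(2,\mathbb Z)$ that acts on $z_0$ preserves $\rho$ and allows us to assume $a=0$, $s_2\neq0$. Then $s(Y)=0$ gives $\rho\le\Delta y_0/4s_2^2$. Since $y_0$ is bounded on the orbit of the disc, such branches do not occur for large $t$.

There remain finitely many orbits of branches $z_1=\alpha z_0+\alpha'$ with rational $\alpha,\alpha'$. The orbit of $z_1=0$ is the divisor of
$$\vartheta(z_0,z_1/n)\,e^{\pi iz_2/n^2},$$
where $\vartheta$ is the odd Jacobi theta function. The substitutions multiply this function by roots of unity of bounded order. The same holds after composing it with a substitution with rational $\lambda,\mu$, and this covers all $\alpha,\alpha'$. So a power of the function is a local equation for a multiple of the branch. ∎

Hence finite generation only has to be checked for the stalks at the cusps. By faithful flatness we may use the analytic stalks. All cusps are conjugate under $\mathrm{Sp}(4,\mathbb Z)$, and from now on $x$ is the standard one.

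Let $C$ be the cone of positive definite real symmetric $2\times2$ matrices. The group $\mathcal U$ acts by $U\cdot Y=UY\,{}^tU$. We identify $C/\mathbb R_{>0}$ with the upper half plane $\mathbb H$ through
$$\xi\longmapsto\begin{pmatrix}|\xi|^2&\mathrm{Re}\,\xi\\ \mathrm{Re}\,\xi&1\end{pmatrix}.$$
Let $M$ be the lattice of linear forms $m(Y)=m_0y_0+m_1y_1+m_2y_2$ with integral coefficients. We also write $m$ as the polynomial $m_0\xi^2+m_1\xi+m_2$. We put $q^m=e^{2\pi i\,m(Z)/n}$. On forms and functions $\mathcal U$ acts by $(Uf)(Z)=f(U^{-1}\cdot Z)$.

Let $C_t$ be the convex set of all $Y\in C$ with ${}^tgYg>t$ for all $g\in\mathbb Z^2\setminus\{0\}$, and put
$$W_t=\{Z;\ \mathrm{Im}\,Z\in C_t\}\,/\,n\,\mathrm{Sym}_2(\mathbb Z).$$
For large $t$ we have $W_t/\mathcal U=V_t\cap X^\circ$, where the $V_t$ form a fundamental system of neighborhoods of $x$ (see [Fr]). We enlarge $t$ whenever necessary.

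A primitive $s\in M$ of positive discriminant vanishes on a geodesic of $\mathbb H$. Its image in $F$ joins two punctures if the discriminant is a square, and is closed otherwise. Since $\mathcal U$ has no elliptic elements, $-s\notin\mathcal Us$. For a root of unity $\zeta$ we define the $\mathcal U$-invariant divisor
$$H(s,\zeta)=\sum_{s'\in\,\mathcal Us}\{q^{s'}=\zeta\}.$$

**1.4 Lemma.** *For large $t$, the inverse image of a Humbert surface in $W_t$ is a finite sum of divisors $H(s,\zeta)$.*

*Proof.* For $a\ne0$ the equation can be written as $\det(Z+S)=-\Delta/4a^2$ with a real matrix $S$. This gives $\det Y\le\Delta/4$, which is impossible on $C_t$ for large $t$. For $a=0$ the forms $s$ of discriminant $\Delta$ fall into finitely many $\mathcal U$-orbits. For each $s$ there are finitely many $d$ modulo translations. ∎

## 2. The class of a divisor at a cusp

A holomorphic function on $W_t$ has an absolutely convergent expansion $g=\sum a(m)q^m$. We call a subset of $M$ *tame* if $m\mapsto m(Y)$ is bounded below on it for every rational $Y\in C$. We call $g$ tame if its support is tame.

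Any compact subset of $C$ lies in the interior of a cone spanned by finitely many rational points of $C$. Hence the minimum of the forms in a non-empty tame set is, locally on $C$, a minimum of finitely many of them. For tame $g\neq0$ we put
$$v_Y(g)=\min\{m(Y);\ a(m)\ne0\}.$$

**2.1 Lemma.** *Holomorphic germs at $x$ are tame and satisfy $v_Y\ge0$. A holomorphic quotient of tame functions is tame. Moreover $v_Y(gg')=v_Y(g)+v_Y(g')$.*

*Proof.* Let $Y$ be integral and primitive. Choose a basis of $M$ with values $0,0,1$ at $Y$. The corresponding monomials embed $W_t$ in $(\mathbb C^*)^3$. Put $E=(\mathbb C^*)^2\times\{0\}$. Then $W_t\cup E$ is open in $(\mathbb C^*)^2\times\mathbb C$, and the map to $X$ extends continuously by $E\to\{x\}$.

The values $m(Y)$ are bounded below on the support of $g$ exactly when $g$ is meromorphic along $E$. In that case $v_Y(g)$ is its order along $E$. All claims follow, and they extend to real $Y$ by homogeneity and continuity. ∎

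Fix $Y_0\in C$ on which no non-zero element of $M$ vanishes, and let $\varepsilon(s)$ be the sign of $s(Y_0)$. For primitive $s$ of positive discriminant we put
$$h_s(Y)=\sum_{s'\in\,\mathcal Us}\min\bigl(0,\varepsilon(s')s'(Y)\bigr).$$
The unit vectors $s'/\|s'\|$ accumulate only at forms of discriminant zero, and these have no zero on $C$. So on a compact subset of $C$ we have, for some $\eta>0$,
$$\varepsilon(s')s'(Y)\ge \eta\|s'\|\quad\text{for almost all }s'.\tag{1}$$
Thus the sum is locally finite. The function $h_s$ is concave and piecewise linear, and it jumps by $s'$ along the geodesic $s'=0$. It satisfies
$$Uh_s=h_s+b_s(U),$$
where $b_s(U)$ is the sum of the $s'$ that separate $Y_0$ from $U\cdot Y_0$, each taken with the sign that is positive at $U\cdot Y_0$.

The map $b_s:\mathcal U\to M$ is the classical bending cocycle. Its class depends only on the geodesic $\gamma\subset F$ defined by $s$. We denote it by $\beta(\gamma)\in H^1(\mathcal U,M_{\mathbb Q})$.

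The following is the local Borcherds product of [FS], Sect. 4.

**2.2 Lemma.** *The product*
$$B_{s,\zeta}=\prod_{s'\in\,\mathcal Us}\Bigl(1-(\zeta^{-1}q^{s'})^{\varepsilon(s')}\Bigr)$$
*is a tame function with divisor $H(s,\zeta)$. One has $UB_{s,\zeta}=\pm\zeta^{j}q^{b_s(U)}B_{s,\zeta}$, where the sign and the integer $j$ depend on $U$.*

*Proof.* By (1) the product converges. Apart from finitely many factors it also converges near each divisor $E$ in the proof of 2.1, so it is tame. Applying $U$ replaces $Y_0$ by $U\cdot Y_0$. This changes only the factors of the separating $s'$, and for them we use $1-w^{-1}=-w^{-1}(1-w)$. ∎

Let $D$ be a divisor near $x$. An *equation* of $D$ is a quotient $B$ of tame functions whose divisor on $W_t$ is the inverse image of $D$, and which satisfies
$$UB=q^{c(U)}B\qquad(U\in\mathcal U)$$
for some $c(U)\in M$. Then $c$ is a cocycle. By 1.2, 1.4 and 2.2, every Weil divisor on $X$ has a positive multiple $rD$ that admits an equation. We define
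$$\mathrm{cl}_x(D)=[c]/r.$$

**2.3 Lemma.** *The class $\mathrm{cl}_x(D)$ is well defined and additive. The class of $H(s,\zeta)$ is $\beta(\gamma)$. If $\mathrm{cl}_x(D)=0$, then $D$ is $\mathbb Q$-Cartier at $x$.*

*Proof.* Two equations of one divisor differ by a unit. Since $W_t$ is homotopy equivalent to a torus, this unit has the form $q^me^g$ with holomorphic $g$. Comparing winding numbers shows that the cocycles differ by $Um-m$. The second statement follows from 2.2.

If the class is zero, then some multiple of $D$ has an equation $B$ with $c(U)=Um-m$, $m\in M$. The function $q^{-m}B$ is invariant. It extends meromorphically over the boundary, which has codimension two. ∎

**2.4 Lemma.** *A class has at most one representation $\sum w_i\beta(\gamma_i)$ with a multicurve $\{\gamma_i\}$ and positive weights.*

*Proof.* Take two representations and the corresponding concave functions $h=\sum w_ih_{s_i}$ and $h'$. After adding a linear form to $h'$, the difference $f=h'-h$ is invariant. So $f/\sqrt{\det Y}$ is a continuous function on $F$.

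Near a puncture, which we move to $\infty$, the function $f$ is a translation invariant linear form. Hence $f/\sqrt{\det Y}$ is a multiple of $1/\mathrm{Im}\,\xi$ there. It follows that $f/\sqrt{\det Y}$ is bounded. On the disc $\mathrm{tr}\,Y=1$, the function $f$ therefore extends continuously by zero to the boundary circle.

The closure of a maximal domain of linearity of $h$ is the convex hull of its points on this circle. On it $f$ is concave, so $f\ge0$. By symmetry $f=0$. Thus $h$ and $h'$ have the same corners and the same jumps. ∎

## 3. Small modifications from simple geodesics

**3.1 Proposition.** *Assume $\mathrm{cl}_x(D)=\sum_{i=1}^r w_i\beta(\gamma_i)$ with a multicurve $\{\gamma_i\}$ and positive rational weights. Then $\mathcal R(D)$ is finitely generated at $x$. Near $x$ the space $\mathrm{Proj}\,\mathcal R(D)$ depends only on the multicurve.*

*Proof.* Let $s_i$ define $\gamma_i$. Let $D_i^\pm$ be the divisor on $V=V_t$ given by $H(s_i,\pm1)$. By 2.3 we may assume $D=2\sum w_iD_i^+$ with integers $w_i$. The function
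$$f_i=(B_{s_i,1}/B_{s_i,-1})^2$$
is invariant, and its divisor on $V$ is $2D_i^+-2D_i^-$.

If $q^{s'}=\pm1$ at $Z$, then $s'(\mathrm{Im}\,Z)=0$. The lifts of the $\gamma_i$ are pairwise disjoint, so the $2r$ divisors $D_i^\pm$ are pairwise disjoint in $V\cap X^\circ$. On them the image of $\mathrm{Im}\,Z$ stays in a compact subset of $F$. Hence $x$ is their only boundary point. So we obtain a holomorphic map
$$f=(f_1,\dots,f_r):V\setminus\{x\}\longrightarrow(\mathbb P^1)^r.$$
Let $\pi:V'\to V$ be the normalization of the closure of its graph.

We claim that $\pi^{-1}(x)$ has dimension at most one. Otherwise there are $i\ne j$ such that the closure $G$ of the graph of $(f_i,f_j)$ contains $\{x\}\times\mathbb P^1\times\mathbb P^1$. Since $D_i^+\cap D_j^+=\{x\}$, the two equations $f_i=f_j=0$ then define a single point of the threefold $G$. This is impossible.

So $\pi$ is small. The line bundle $L=f^*\mathcal O(w_1,\dots,w_r)$ on $V'$ is relatively ample and equals $\mathcal O(D)$ outside $\pi^{-1}(x)$. Therefore $\mathcal O(kD)=\pi_*L^k$. The algebra is finitely generated and its Proj is $V'$, which does not depend on the weights. ∎

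## 4. The converse

Let $D$ be a Weil divisor on $X$ with an equation $B$ and cocycle $c$. Multiplication by $B^k$ identifies the analytic stalk $\mathcal O_X(kD)_x$ with
$$R_k=\{g\ \text{holomorphic on some }W_t;\ \ Ug=q^{kc(U)}g\ \text{ for all }U\in\mathcal U\}.$$
By 2.1 these functions are tame. The ring $R_0$ is the local ring at $x$, and we denote its maximal ideal by $\mathfrak m$. We put
$$h(Y)=\inf\{v_Y(g)/k;\ \ k\ge1,\ 0\ne g\in R_k\}.\tag{2}$$

**4.1 Proposition.** *Assume that $R=\bigoplus R_k$ is a finitely generated $R_0$-algebra. Then there are a multicurve $\{\gamma_i\}$, defined by forms $s_i$, and positive rational numbers $w_i$ such that $h-\sum w_ih_{s_i}$ is linear. In particular $\mathrm{cl}_x(D)=\sum w_i\beta(\gamma_i)$.*

*Proof.* After passing to a multiple of $D$, we may assume that $R_1$ generates $R$. By 1.1 and 1.3, the morphism $\mathrm{Proj}\,R\to\mathrm{Spec}\,R_0$ is a base change of a small modification of a threefold. So its closed fibre has dimension at most one, and all other fibres are finite.

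Let $S\subset M$ be the union of the supports of the elements of $R_1$. It is tame, since $R_1$ is a finite $R_0$-module. We have
$$h(Y)=\min_{m\in S}m(Y).$$
The transformation law of $g\in R_1$ says that its coefficients are constant on the orbits of the affine action $m\mapsto Um-c(U)$. Hence $S$ is invariant under this action and $Uh=h+c(U)$.

We need a supply of sections. For a finite set $\Phi\subset S$, let $\theta_\Phi$ be the sum of the $q^m$ over the union of the orbits of the elements of $\Phi$. The sum over one orbit is a constant multiple of a subseries of an element of $R_1$, so it converges. Thus $\theta_\Phi\in R_1$. The transformation law then shows
$$\theta_\Phi(jZ)\in R_j\qquad\text{for all }j\ge1.\tag{3}$$

*First step: $h$ has no vertices.* For $Y\in C$ let $\Phi$ be the finite set of $m\in S$ with $m(Y)=h(Y)$. We claim that $\Phi$ lies on an affine line. Consider the ring homomorphism
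$$R\longrightarrow\mathbb C[M][T],\qquad R_k\ni\sum a(m)q^m\longmapsto T^k\!\!\sum_{m(Y)=kh(Y)}\!\!a(m)q^m.$$
It kills $\mathfrak m$. Since the closed fibre has dimension at most one, the image has Krull dimension at most two.

By (3) the image contains all power sums $\sum_{m\in\Phi}(Tq^m)^j$. So each $Tq^m$, $m\in\Phi$, is integral over it. Three affinely independent elements of $\Phi$ would give three algebraically independent monomials $Tq^m$. This proves the claim.

Near $Y$, the function $h$ is therefore linear or the minimum of two linear forms. Its corner locus in $\mathbb H$ is a locally finite, $\mathcal U$-invariant union of disjoint complete geodesics, which we call *walls*. Along a wall we have $h=m=m'$ with fixed $m,m'\in S$. The difference $m-m'$ is a non-zero multiple of the primitive form $s$ that defines the wall.

*Second step: no wall ends in a puncture.* Assume that one does. After a conjugation by $\mathrm{SL}(2,\mathbb Z)$ it ends at $\xi=0$, which is the ray of $\mathrm{diag}(0,1)$. Then $s_2=0$ and $s_1\ne0$. Hence
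$$m_2=m_2',\qquad m_1\ne m_1'.$$

Every exponent $l$ of an element of $R_k$ satisfies $l\ge kh=km$ on the wall. Passing to the end point gives $l_2\ge km_2$. Keeping only the terms with $l_2=km_2$ therefore defines a homomorphism of graded rings $g\mapsto g^*$.

On $R_0$ this is Siegel's $\Phi$-operator, that is, the restriction to a branch of a boundary curve. Its values are functions of $z_0$ alone, and its kernel is a prime ideal $\mathfrak p\ne\mathfrak m$. The fibre of $\mathrm{Proj}\,R$ over $\mathfrak p$ is finite. So a quotient $g_1^*/g_2^*$ of elements of the same degree is algebraic over the field of fractions of $R_0/\mathfrak p$. In particular it does not depend on $z_1$.

Put $\varphi=\theta_{\{m,m'\}}^*$. This is a sum of monomials with coefficient one, and it contains $q^m$ and $q^{m'}$. By (3), the function $\varphi(jZ)/\varphi(Z)^j$ does not depend on $z_1$. We compare its values at
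$$iY\qquad\text{and}\qquad iY+P_j,\qquad P_j=\begin{pmatrix}0&n/j\\ n/j&0\end{pmatrix}.$$
The numerators agree, because $jP_j$ is a period. Hence $|\varphi(iY+P_j)|=\varphi(iY)$.

All terms of $\varphi(iY)$ are positive, so all terms of $\varphi(iY+P_j)$ have the same argument. For $q^m$ and $q^{m'}$ this means $m_1\equiv m_1'\pmod j$. Since $j$ is arbitrary, this contradicts $m_1\ne m_1'$.

*Third step.* Every wall is defined by an integral form and does not end in a puncture. So its image in $F$ is closed. Since the walls are disjoint, these images are simple and pairwise disjoint. There are only finitely many of them, because $F$ has finite type.

If $w_is_i$ are the jumps of $h$, then $h-\sum w_ih_{s_i}$ has no corners. It is a linear form $l\in M$, and
$$c(U)-\sum w_ib_{s_i}(U)=Ul-l.\qquad∎$$

Theorem A follows from 1.3, 2.4, 3.1 and 4.1.

## 5. The product locus

The forms of discriminant one define the edges of the Farey triangulation of $\mathbb H$. Their images in $F$ will be called *edges*. They are pairwise disjoint, and each joins two different punctures. For an edge $e$, let $\delta_e$ be the simple closed geodesic that surrounds $e$ and its two punctures.

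Take for $e$ the edge with form $\xi$, which joins $0$ and $\infty$. Together with its two punctures, $\delta_e$ bounds a pair of pants whose group is generated by
$$A=\begin{pmatrix}1&n\\0&1\end{pmatrix},\qquad A'=\begin{pmatrix}1&0\\n&1\end{pmatrix}.$$
The lifts of $\delta_e$ to the right and to the left of the imaginary axis are the axes of $AA'^{-1}$ and $A^{-1}A'$. Their forms are
$$p_+=\xi^2-n\xi+1,\qquad p_-=\xi^2+n\xi+1.$$

**5.1 Lemma.** *For every edge $e$ one has $\beta(\delta_e)=2n\,\beta(e)$.*

*Proof.* All edges are conjugate under $\mathrm{SL}(2,\mathbb Z)$, so we take the one above. The pair of pants cut along $e$ is an annulus. Each lift of this annulus is a strip between one lift of $\delta_e$ and a chain of lifts of $e$.

We define an invariant function $f$ on $C$. Outside the strips it is zero. On a strip it is the primitive form of the adjacent lift of $\delta_e$, with the sign that is positive on the strip.

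On the two sides of the imaginary axis $f$ equals $p_-$ and $p_+$, and $p_+-p_-=-2n\xi$. So $f$ is continuous. It has concave corners of weight $2n$ along the lifts of $e$, and convex corners of weight one along the lifts of $\delta_e$. Hence $f-2nh_\xi+h_{p_+}$ is linear, and the claim follows. ∎

The branches of $H$ at $x$ are given by $s(Z)=d$, where $s$ has discriminant one and, after a choice of sign, $(s,d)\equiv(\xi,0)\pmod n$. So $\mathrm{cl}_x(H)$ is a sum of classes $\beta(e)$ of distinct edges, which we call the edges of $H$. The same holds for $H'$, with $\xi-1$ in place of $\xi$.

The edges that end in the puncture $\infty$ have the forms $\pm(\xi-j)$, and those that end in $0$ have the forms $\pm\xi(j\xi+1)$, with $j$ modulo $n$. At each puncture these forms are distinct modulo $n$ up to sign. We draw two conclusions.

1. Different edges of $H$ have no puncture in common.
2. The edge $\xi-1$ is the only edge of $H'$ that ends in $\infty$, and no edge of $H'$ ends in $0$.

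**5.2 Lemma.** *The algebra of every component of the product locus is finitely generated. The multicurve of $H$ at $x$ contains the geodesic $\delta$ defined by $p_+$.*

*Proof.* By conclusion 1, the geodesics $\delta_e$, for $e$ an edge of $H$, form a multicurve. By 5.1,
$$\mathrm{cl}_x(H)=\frac1{2n}\sum_e\beta(\delta_e).$$
Any pair consisting of a component of the product locus and a cusp on it is conjugate to $(H,x)$. Now apply Theorem A. ∎

We use the invariant bilinear form $\langle m,m'\rangle=m_1m_1'-2m_0m_2'-2m_2m_0'$ on $M$. Let $U_\delta\in\mathcal U$ generate the stabilizer of $p_+$. The Margulis invariant
$$\mu(c)=\langle c(U_\delta),p_+\rangle$$
vanishes on coboundaries, so it is a linear form on $H^1(\mathcal U,M_{\mathbb Q})$.

Choose the base point $Y_0$ close to the axis of $U_\delta$. Then $\mu(\beta(\gamma))$ is a sum of terms $\pm\langle s',p_+\rangle$, one for each transversal intersection of $\gamma$ with $\delta$. In particular, $\mu$ vanishes on the components of any multicurve that contains $\delta$.

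**5.3 Lemma.** *One has $\mu(\mathrm{cl}_x(H))=0$ and $\mu(\mathrm{cl}_x(H'))=\pm(n-2)$.*

*Proof.* The first equation follows from 5.2. Geodesics realize minimal intersection numbers. So an edge of $H'$ meets $\delta$ at most as often as it ends in $0$ or $\infty$. By conclusion 2 there is at most one intersection in total. It occurs, since $p_+(1)<0$. Finally $\langle\xi-1,p_+\rangle=2-n$. ∎

*Proof of Theorem B.* The first statement is contained in 5.2. Assume that the bigraded algebra is finitely generated at $x$.

Choose equations $B,B'$ of $2H,2H'$, and let $h_{a,b}$ be the function (2) for the equation $B^aB'^b$. Let $g_1,\dots,g_N$ be homogeneous generators over $R_0$, of degrees $d_i\in\mathbb N^2\setminus\{0\}$. Since $v_Y$ is a valuation, we have
$$h_{a,b}(Y)=\min\Bigl\{\sum\lambda_iv_Y(g_i);\ \ \lambda_i\ge0,\ \sum\lambda_id_i=(a,b)\Bigr\}.$$
This is a continuous convex function of $(a,b)$.

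Let $\sigma$ be the sector between the ray of $(1,0)$ and the next ray that contains some $d_i$. The minimum is attained with at most two non-zero $\lambda_i$, and the admissible pairs of indices are the same throughout the interior of $\sigma$. So the function is also concave there. Hence it is linear on $\sigma$, for every $Y$. For large $a$ we obtain
$$h_{a+1,1}=h_{a,1}+h_{1,0}.$$

The algebra belonging to any single ray is finitely generated, so 4.1 applies to these three functions. By 2.4 and 5.2, the lifts of $\delta$ are corners of $h_{1,0}$. Corners of concave functions cannot cancel. So $\delta$ belongs to the multicurve of $(a+1)H+H'$, and
$$\mu\bigl(\mathrm{cl}_x((a+1)H+H')\bigr)=0.$$
For $n\ge3$ this contradicts 5.3.

Now let $\tilde X\to X$ be Igusa's compactification, or any projective resolution, with exceptional divisors $E_i$. Let $\lambda$ be an ample divisor on $X$. Suppose that $\tilde X$ is a Mori dream space [HK]. Then the section ring of the monoid generated by the pull back of $\lambda$, the transforms of $H,H'$, and the $E_i$ is finitely generated. This ring maps onto
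$$\bigoplus_{k,a,b\ge0}H^0(X,k\lambda+aH+bH').$$
Localizing at a section of a multiple of $\lambda$ that does not vanish at $x$ shows that the bigraded algebra is finitely generated at $x$. We have just excluded this.

For $n=2$ Igusa's compactification is $\overline M_{0,6}$, whose Cox ring is finitely generated [Ca]. For $n=1$ it is a finite quotient of this variety, so it is also a Mori dream space. ∎

## 6. Level three

For $n=3$ the surface $F$ is a sphere with four punctures, and the six edges form a tetrahedron. Opposite edges give the same geodesic $\delta_e$. We obtain three geodesics $\delta_1,\delta_2,\delta_3$, which belong to the edges $\xi$, $\xi-1$ and $\xi^2-\xi$. An element of $\mathrm{SL}(2,\mathbb Z)$ permutes them cyclically.

We need three classical facts about the Teichmüller space $\mathcal T$ of $F$, which has dimension two. For a simple closed geodesic $\gamma$ with length function $\ell_\gamma$, define $m_\gamma$ by
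$$3m_\gamma=2\cosh(\ell_\gamma/4).$$

**(a)** The triples of simple closed geodesics that meet pairwise in two points are the vertices of a trivalent tree, and every simple closed geodesic occurs in such a triple. For each triple one has
$$m_1^2+m_2^2+m_3^2=3m_1m_2m_3$$
on $\mathcal T$. Passing to an adjacent triple replaces one $m_k$ by $3m_im_j-m_k$. These are Fricke's trace relations, written for the traces $2-9m_\gamma^2$ (see [Go]; for the connection with Markov numbers see [LS]).

**(b)** The tangent space of $\mathcal T$ at $F$ is the parabolic subspace of $H^1(\mathcal U,M_{\mathbb R})$, where $M_{\mathbb R}\cong\mathfrak{sl}_2(\mathbb R)$. The class $\beta(\gamma)$ is a positive multiple of the infinitesimal twist along $\gamma$.

**(c)** The twist along $\gamma$ is the Hamiltonian vector of $\ell_\gamma$ for a fixed symplectic form on $\mathcal T$ ([Wo]).

**6.1 Lemma.** *The classes $\beta(\delta_1),\beta(\delta_2)$ are a basis of this tangent space. In this basis, the rays spanned by the classes of simple closed geodesics are exactly the rays spanned by the Markov vectors.*

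*Proof.* The six edges have distinct forms modulo $3$ up to sign, so $H$ and $H'$ each have one edge. By 5.1,
$$\mathrm{cl}_x(H)=\beta(\delta_1)/6,\qquad \mathrm{cl}_x(H')=\beta(\delta_2)/6.$$
The first class is non-zero by 2.4, and the two are independent by 5.3.

By (b) and (c) there is a linear isomorphism $J$ from the cotangent space to the tangent space such that $J(dm_\gamma)$ is a positive multiple of $\beta(\gamma)$ for every $\gamma$. By the cyclic symmetry we can normalize it so that $J(dm_{\delta_i})=\beta(\delta_i)$ for $i=1,2,3$.

The $\delta_i$ form a triple as in (a). Their trace is $2-n^2=-7$, so $m_{\delta_i}=1$ at $F$. Differentiating the cubic equation there gives $\sum dm_{\delta_i}=0$. Hence the vectors $J(dm_{\delta_i})$ are $(1,0)$, $(0,1)$ and $(-1,-1)$. The derivative of the exchange relation in (a) is the rule that defines the Markov vectors. ∎

Differentiated Markov recursions of this kind have been studied under the name of shadow sequences [Ov].

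*Proof of Theorem C.* A multicurve on $F$ has at most one component. At $x$ the class of $aH+bH'$ is $(a,b)/6$. By Theorem A and 6.1, the stated condition is necessary.

At any other cusp, six times the class is either a non-negative multiple of some $\beta(\delta_i)$, or it is $a\beta(\delta_i)+b\beta(\delta_j)$ with $i\ne j$. The set of Markov vectors is invariant under the linear maps that permute $v_1,v_2,v_3$. So the condition is also sufficient.

Modulo $3$ the exchange rule reads $v_k\mapsto-v_k$. Hence every Markov vector is congruent to $\pm(1,0)$, $\pm(0,1)$ or $\pm(1,1)$, and the sum of its coordinates is prime to $3$. So it is never a multiple of a primitive vector $(a,b)$ with $3\mid a+b$.

Let $H''$ be the component of the product locus whose edge at $x$ is opposite to that of $H$. The reduced divisor $H+H'+H''$ has the class $(2,1)/6$ at $x$. Its algebra is therefore not finitely generated.

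Finally, suppose that $X'\to X(3)$ is small and projective, and that $X'$ is $\mathbb Q$-factorial. Take a relatively ample divisor $D$. Then $D+uH+u'H'$ is relatively ample for all small rational $u,u'$. By 1.1 and Theorem A, all rational points of some non-empty open subset of the plane lie on rays of Markov vectors. But the directions of the primitive vectors $(a,b)$ with $3\mid a+b$ are dense. This is a contradiction. ∎

**Final Remark.** Our arguments use that the cone at a cusp is the cone over a hyperbolic plane. They do not address Shepherd-Barron's question in genus $g\ge3$.
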